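\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{times}

\newtheorem{theo}{Theorem}[section]
\newtheorem{thm}[theo]{Theorem}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{dfn}[theo]{Definition}
\newtheorem*{staa}{Standing Assumption}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\uc}{\mathbb{S}}
\newcommand{\cdisk}{\overline{\mathbb{D}}}
\newcommand{\sm}{\setminus}
\newcommand{\si}{\sigma}
\newcommand{\0}{\emptyset}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\cv}{\mathrm{CV}}
\newcommand{\bd}{\mathrm{Bd}}
\newcommand{\dist}{\mathrm{dist}}

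\begin{document}

\title[Asphericity of polynomial Hurwitz varieties]{Linked critical sets and the asphericity\\ of polynomial Hurwitz varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The monic centered polynomials of degree $d$ with prescribed
ramification over a finite set form a Hurwitz variety. These varieties
are the building blocks in Calegari's description of the shift locus,
and he proved that in degree three their components are $K(\pi,1)$
spaces. We prove this in every degree. We define a distance between
polynomials by recording how their critical sets are linked, and we show
that it makes each slice with fixed critical leaves an injective metric
space.
\end{abstract}

\maketitle

\section*{Introduction}

A basic problem about complex polynomials of degree $d$ is to understand
the topology of the sets defined by conditions on critical values. The
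classical example is the set of monic centered polynomials for which $0$
is not a critical value. It is a $K(\pi,1)$ space for the braid group
\cite{fn62}. Thurston gave a combinatorial model of this set, namely the
space of critical portraits \cite{tby20}.

Similar sets, with several special values in place of one, arise in
dynamics. Fix a finite set $Z\subset\C$ and prescribe the local degrees
at the preimages of each point of $Z$. The monic centered polynomials of
degree $d$ with these data form a \emph{Hurwitz variety}. For example,
the polynomials $p$ such that both $p$ and $p-1$ have simple roots form
one; it is the complement of two parallel copies of the discriminant.
Calegari \cite{cal21} described the \emph{shift locus}, the set of
polynomials all of whose critical points escape, as a complex of spaces.
The pieces of this complex are modeled on iterated bundles of Hurwitz
varieties. He proved that the components of Hurwitz varieties of degree
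three are aspherical, and that so are the shift loci of degrees three
and four. His work leaves open whether Hurwitz varieties of higher
degree are aspherical.

The difficulty is that critical values outside $Z$ may collide. If they
were required to be distinct, the variety would be a covering of a
configuration space. Collisions make this covering branched. If $Z$ is
one point, the variety can be described by the roots instead, but for
larger $Z$ the preimages of different points of $Z$ cannot be moved
independently.

In this paper we prove that \emph{every component of every Hurwitz
variety is a $K(\pi,1)$ space}. By the exact sequence of a fibration,
the same then holds for iterated bundles of Hurwitz varieties.
Asphericity of the whole shift locus depends also on how its pieces are
glued, and we do not decide it.

Our language of tags and linkage follows the work of Blokh, Oversteegen, Ptacek and Timorin
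\cite{bopt17} on cubic laminations. They fix a critical leaf, tag the
remaining critical set by its image, and compare two laminations of the
resulting slice through the linkage of their critical sets. Their main
tool, \emph{smart criticality} \cite{bopt20}, is to choose critical
chords that avoid a given leaf. We use a similar, but quantitative, comparison.
The distance between two polynomials will be the largest distance
between the tags of two linked critical sets, one from each polynomial.
A choice of critical sets that avoid given ones will then show that
balls in a slice have the Helly property.

The closest earlier results concern the case of one special value. The
dual braid complex of Brady \cite{bra01} (see also \cite{bes15,bm10}) is
the space of polynomials with critical values in a circle. Dougherty and
McCammond \cite{dm24} studied this space, and also those defined by an
interval, a rectangle and an annulus. Huang and Osajda \cite{ho21} and
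Haettel \cite{hae24} showed that braid groups act on Helly graphs and on
injective spaces. For an interval, our Theorem B amounts to Haettel's
theorem on orthoscheme complexes of lattices, applied to noncrossing
partitions. The plan of proving asphericity by a local $\ell^\infty$
curvature condition is taken from these papers, and our metric is
modeled on the tight span of Isbell and Dress \cite{isb64,dre84}. It is
not a $\mathrm{CAT}(0)$ metric, unlike the one found in \cite{cal21} in
degree three.

Here is an outline of the paper, with informal versions of the
definitions. In Section~\ref{s:prelim} we recall Hurwitz varieties,
critical portraits and injective metric spaces. If all critical values
of a polynomial lie in a tree $T\subset\C$, then the polynomial is
encoded by a critical portrait whose sets are tagged by points of $T$. A
\emph{slice} is obtained by fixing the critical sets tagged by some
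endpoints of $T$.

In Section~\ref{s:results} we state the main results. In
Section~\ref{s:linked} we show that linkage defines a metric. In
Section~\ref{s:slices} we construct a portrait that avoids given
critical sets as far as possible, and deduce that slices are injective.
In Section~\ref{s:spine} we push the remaining critical values onto a
graph. This deforms a Hurwitz variety onto a compact space that looks
locally like a slice, and a Cartan--Hadamard theorem finishes the proof.

\section{Preliminaries}\label{s:prelim}

Fix $d\ge2$. Let $\Pc\cong\C^{d-1}$ be the space of monic centered
polynomials of degree $d$. Write $\cv(p)$ for the collection of the
$d-1$ critical values of $p$, counted with multiplicity. We use the
following classical fact (see \cite{loo74} and \cite[Chapter 5]{lz04}).

\begin{thm}[Lyashko, Looijenga]\label{t:ll}
The map $\cv:\Pc\to\mathrm{Sym}^{d-1}(\C)$ is continuous and proper, and
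its fibers are finite.
\end{thm}

For $X\subset\C$, let $\Pc(X)$ be the set of all $p\in\Pc$ whose critical
values lie in $X$. If $X$ is compact, then so is $\Pc(X)$.

\subsection{Hurwitz Varieties}

\begin{dfn}[Hurwitz varieties, cf.\ \cite{cal21}]
Let $Z\subset\C$ be a nonempty finite set, and let $\lambda_z$ be a
partition of $d$ for each $z\in Z$. The \emph{Hurwitz variety}
$\Hc=\Hc(Z,\lambda)$ consists of all $p\in\Pc$ such that, for each
$z\in Z$, the local degrees of $p$ at the points of $p^{-1}(z)$ are the
parts of $\lambda_z$. Critical values outside $Z$ are called
\emph{free}. For $X\subset\C\sm Z$, let $\Hc_X$ be the set of all
$p\in\Hc$ whose free critical values lie in $X$.
\end{dfn}

The multiplicity of $z\in Z$ in $\cv(p)$ is determined by $\lambda_z$.
Hence all $p\in\Hc$ have the same number $r$ of free critical values,
counted with multiplicity, and these depend continuously on $p$. In
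particular, every compact subset of $\Hc$ lies in $\Hc_X$ for some
compact $X\subset\C\sm Z$.

\begin{lem}\label{l:compact}
If $X\subset\C\sm Z$ is compact, then $\Hc_X$ is compact.
\end{lem}

\begin{proof}
For $p$ in the compact set $\Pc(X\cup Z)$, the local degrees over
$z\in Z$ are the cycle lengths of the monodromy along a fixed small
circle around $z$. They are locally constant, so $\Hc_X$ is closed in
$\Pc(X\cup Z)$.
\end{proof}

\subsection{Critical Portraits and their Regions}\label{ss:regions}

Identify the boundary $\uc$ of the closed unit disk $\cdisk$ with
$\R/\Z$, and set $\si(x)=dx$.

\begin{dfn}[Critical sets and portraits]
A \emph{critical set} $C$ is the convex hull of $k\ge2$ points of $\uc$
with the same $\si$-image. This image is the \emph{angle} $\si(C)$ of
$C$, and $k-1$ is the \emph{multiplicity} of $C$. If $k=2$, then $C$ is a
\emph{critical chord} and is regarded as its own edge. A \emph{critical
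collection} is a family of pairwise disjoint critical sets. It is a
\emph{critical portrait} if its total multiplicity is $d-1$. The
\emph{regions} of a critical collection are the components of the
complement of its sets in $\cdisk$.
\end{dfn}

Two critical sets with different angles have no common vertex. If they
meet, then an edge of one crosses an edge of the other in the open disk,
so that the sets are \emph{linked}.

Regions are convex, and a collection of total multiplicity $m$ has $m+1$
of them. The boundary $\bd(U)$ of a region $U$ consists of circle arcs
and edges of critical sets. Extend $\si$ to $\bd(U)$ by making it
constant on each edge. This map winds around $\uc$ in the positive
direction $e_U\ge1$ times, and $\sum_U e_U=d$. If $t$ is not the angle of
a set of the collection, then $U$ contains exactly $e_U$ points of
$\si^{-1}(t)$.

A critical portrait has $d$ regions, so all $e_U$ equal $1$. This gives
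the following lemma.

\begin{lem}\label{l:region}
Let $U$ be a region of a critical portrait. Under $\si:\bd(U)\to\uc$,
the preimage of an arc is an arc, and the preimage of a point is a point
or a single edge.
\end{lem}

\subsection{Polynomials with Critical Values in a Tree}

By a \emph{tree} we mean a nondegenerate finite piecewise linear tree
$T\subset\C$ with a path metric $\dist$ that induces its topology, and
with a chosen endpoint $o$, the \emph{root}. Its \emph{vertices} are its
endpoints and branch points. For $s\in T$, let $T_s$ be the set of all
points whose arc to $o$ contains $s$. For any two points $s,s'$, the
subtrees $T_s$ and $T_{s'}$ are nested or disjoint.

Let $\psi:\C\sm\cdisk\to\C\sm T$ be a conformal isomorphism, and let
$\gamma:\uc\to T$ be its boundary extension. Choose $\psi$ so that
$\gamma(0)=o$. The \emph{ray} $R(t)$ is the $\psi$-image of the radial
line of angle $t$; it lands at $\gamma(t)$. Set $I_s=\gamma^{-1}(T_s)$.
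For $s\ne o$ this is a closed interval $[a_s,b_s]\subset(0,1)$, possibly
a point, and $\gamma(a_s)=\gamma(b_s)=s$. Set $a_o=0$ and $b_o=1$. Then
\begin{equation}\label{e:order}
a_v\in I_s\iff v\in T_s,\qquad\text{and}\qquad
a_s<a_v<b_s\ \text{ for }\ v\in T_s\sm\{s\}.
\end{equation}

\begin{dfn}[Tags]
A critical set $C$ is \emph{tagged} if $\si(C)=a_v$ for some $v\in T$.
The point $v$ is then its \emph{tag} $\tau(C)$. A critical collection is
\emph{tagged} if all its sets are.
\end{dfn}

Let $p\in\Pc(T)$. There is a conformal isomorphism $\psi_p$ from
$\C\sm\cdisk$ onto $\C\sm p^{-1}(T)$ with $p(\psi_p(\zeta))=\psi(\zeta^d)$.
We normalize it by requiring $\psi_p'(\infty)$ to be a fixed $d$-th root
of $\psi'(\infty)$. The $\psi_p$-images of radial lines are the
\emph{rays of $p$}.

If $c$ is a critical point of local degree $k$ and $v=p(c)$, then exactly
$k$ rays of $p$ land at $c$ and map to $R(a_v)$. Their angles span a
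critical set with tag $v$. Since rays are disjoint, these sets form a
tagged critical portrait $\Theta(p)$. The next lemma is a standard form
of the Riemann existence theorem (compare \cite{gol94,tby20}).

\begin{lem}\label{l:bij}
The map $p\mapsto\Theta(p)$ is a bijection from $\Pc(T)$ onto the set of
tagged critical portraits.
\end{lem}

\begin{proof}
Let $\Theta$ be a tagged portrait. Slit the plane along the closures of
the rays $R(t)$, where $t$ runs over the angles of $\Theta$. These slits
are pairwise disjoint. Take a copy $\Omega_U$ of the slit plane for each
region $U$. Let $t$ be an angle of $\Theta$ and $\si(x)=t$. Let $U$ and
$U'$ be the regions that contain the points of $\uc$ just before and just
after $x$; they may coincide. Glue the bank of $R(t)$ in $\Omega_U$ that
faces smaller angles to the opposite bank of $R(t)$ in $\Omega_{U'}$. By
Lemma~\ref{l:region}, each bank is used exactly once.

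We obtain a $d$-sheeted branched covering of $\C$. It has one point of
local degree $k$ over $\tau(C)$ for each $C\in\Theta$ with $k$ vertices,
and no other branching. Over $\C\sm T$ it is identified with
$\zeta\mapsto\psi(\zeta^d)$. Hence the covering surface is connected, has
one puncture, and has Euler characteristic $d-(d-1)=1$. So it is
isomorphic to $\C$, and the projection is a polynomial. Exactly one
affine coordinate makes this polynomial $p$ monic and centered and turns
the identification into $\psi_p$. Then $\Theta(p)=\Theta$.

Conversely, cutting along the preimages of the slits shows that each
$p\in\Pc(T)$ is obtained from $\Theta(p)$ by this construction.
\end{proof}

\subsection{Injective Metric Spaces}

\begin{dfn}
A nonempty metric space $(X,\rho)$ is \emph{injective} (or
\emph{hyperconvex}) if closed balls with centers $x_i$ and radii
$r_i\ge0$ have a common point whenever $\rho(x_i,x_j)\le r_i+r_j$ for all
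$i,j$.
\end{dfn}

For compact $X$ it is enough to check finite families of balls. Injective
spaces are geodesic and contractible, and their closed balls are
injective (see \cite{isb64,lan13}). The \emph{combinatorial dimension} of
a metric space is the supremum of the dimensions of the injective hulls
of its finite subsets. These hulls embed in any injective space that
contains the subsets. So an injective space of finite topological
dimension has finite combinatorial dimension.

We need the following Cartan--Hadamard theorem. A version without the
hypothesis on dimension is given in \cite{hae24}.

\begin{thm}[Miesch \cite{mie17}]\label{t:ch}
Let $X$ be a complete, locally compact, simply connected length space.
Suppose that $X$ is locally injective and has locally finite
combinatorial dimension. Then $X$ is injective.
\end{thm}

\section{Main Results}\label{s:results}

Let $T$ be a tree. We compare two polynomials by the linkage of their
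critical sets.

\begin{dfn}[Linking distance]
For $p,q\in\Pc(T)$, set
$$
\rho(p,q)=\max\bigl\{\dist(\tau(C),\tau(C')):\
C\in\Theta(p),\ C'\in\Theta(q),\ C\cap C'\ne\0\bigr\}.
$$
\end{dfn}

Such pairs $C,C'$ always exist, by Lemma~\ref{l:contain} below.

\begin{thmA}
The function $\rho$ is a metric that induces the usual topology on
$\Pc(T)$. Every $p\in\Pc(T)$ has a neighborhood such that, for $q$ in this
neighborhood, $\rho(p,q)$ is the Hausdorff distance in $T$ between the
sets of critical values of $p$ and $q$.
\end{thmA}

\begin{dfn}[Slices]\label{d:slice}
Let $T'\subset T$ be a closed subtree containing $o$, and let $Z$ be a
set of endpoints of $T$ outside $T'$. Let $\Phi$ be a tagged critical
collection, possibly empty, with all tags in $Z$. The \emph{slice}
$\Ss_\Phi$ is the set of all $p\in\Pc(T)$ such that $\Theta(p)$ consists
of the sets of $\Phi$ and of sets with tags in $T'$.
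\end{dfn}

In particular, $\Pc(T)$ itself is a slice.

\begin{thmB}
Every nonempty slice, with the metric $\rho$, is a compact injective
metric space.
\end{thmB}

Slices are local models for Hurwitz varieties, up to homotopy.

\begin{thmC}
Every component of a Hurwitz variety is homotopy equivalent to a compact
length space whose universal cover is injective. This space is
homeomorphic to a finite polyhedron of dimension at most $r$, where $r$
is the number of free critical values.
\end{thmC}

The last theorem is the goal of the paper.

\begin{thmD}
In every degree, every component of a Hurwitz variety $\Hc(Z,\lambda)$ is
a $K(\pi,1)$ space. Its fundamental group is torsion-free and has
solvable word and conjugacy problems.
\end{thmD}

\section{Linked Critical Sets}\label{s:linked}

We start with two lemmas about an arbitrary critical portrait $\Theta$.
The first says that $\Theta$ cannot be close to both of two linked
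chords whose angles are far apart.

\begin{lem}\label{l:cross}
Let $I\subset\uc$ be an arc. Let $c,c'$ be linked critical chords with
$\si(c)\in I$ and $\si(c')\notin I$. Then $c$ meets a set of $\Theta$ with
angle outside $I$, or $c'$ meets a set of $\Theta$ with angle in $I$.
\end{lem}

\begin{proof}
Suppose that neither holds. Then the crossing point of $c$ and $c'$ lies
in no set of $\Theta$, so it is an interior point of a region $U$. The
closure of $c\cap U$ is a segment with endpoints in $\bd(U)$. Each of
these is an endpoint of $c$ or lies in a set of $\Theta$ that meets $c$.
Hence $\si:\bd(U)\to\uc$ maps both of them into $I$. In the same way, it
maps both endpoints of the closure of $c'\cap U$ outside $I$. By
Lemma~\ref{l:region}, the two pairs of endpoints lie in complementary
arcs of $\bd(U)$. Two such segments cannot cross inside the convex set
$U$, a contradiction.
\end{proof}

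\begin{lem}\label{l:contain}
Let $C$ be a critical set. If all sets of $\Theta$ that meet $C$ have
angle $\si(C)$, then $C$ is contained in a set of $\Theta$. In
particular, every critical set meets a set of $\Theta$.
\end{lem}

\begin{proof}
Suppose that an edge $c$ of $C$ meets a region $U$. The closure of
$c\cap U$ is a segment through the interior of $U$, and
$\si:\bd(U)\to\uc$ maps both its endpoints to $\si(C)$. By
Lemma~\ref{l:region}, these endpoints coincide or lie in one edge of $U$,
which is impossible. So the union of the edges of $C$ is covered by the
sets of $\Theta$. Being connected, it lies in one of them, and then so
does $C$.
\end{proof}

Next we compute $\rho$ for nearby polynomials.

\begin{lem}\label{l:local}
Let $p\in\Pc(T)$. For all $q\in\Pc(T)$ close enough to $p$,
$$
\rho(p,q)=\max_{v'\in\cv(q)}\dist(v',\cv(p)),
$$
and this number is the Hausdorff distance between the sets of critical
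values of $p$ and $q$.
\end{lem}

\begin{proof}
Consider the finite set formed by the vertices of $T$ and the critical
values of $p$. Choose $\varepsilon>0$ so that distinct points of this set
are more than $2\varepsilon$ apart. Let $\Sigma$ be the finite set of
points of $T$ at distance exactly $\varepsilon$ from $\cv(p)$. It
contains no vertices.

For $s\in\Sigma$, the line $L_s=R(a_s)\cup\{s\}\cup R(b_s)$ separates
$T_s\sm\{s\}$ from $T\sm T_s$ and contains no critical value of $p$. Its
preimage consists of $d$ disjoint lines. Each of them joins a ray of $p$
with angle in $\si^{-1}(a_s)$ to a ray with angle in $\si^{-1}(b_s)$. Let
$\Lambda_s(p)$ be the corresponding $d$ chords of $\cdisk$. They are
disjoint from the sets of $\Theta(p)$. They cut $\cdisk$ into pieces of
two kinds, according to the two sides of $L_s$. The circle arcs of a
piece of the first kind are mapped by $\si$ into $I_s$, and those of a
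piece of the second kind are mapped outside $I_s$.

Let $q$ be close to $p$. The critical values of $q$ are then within
distance less than $\varepsilon$ of those of $p$, and vice versa. The
lifts of $L_s$ depend continuously on the polynomial, so
$\Lambda_s(q)=\Lambda_s(p)$ for all $s\in\Sigma$.

Take $C'\in\Theta(q)$ with tag $v'$, and let $v$ be the critical value of
$p$ nearest to $v'$. Suppose that $C\in\Theta(p)$ has a tag $w\ne v$. Some
$s\in\Sigma$ separates $v'$ from $w$ in $T$. By \eqref{e:order}, the sets
$C$ and $C'$ lie in pieces of different kinds for this $s$, so they are
disjoint. Thus $C'$ meets only sets of $\Theta(p)$ with tag $v$. By
Lemma~\ref{l:contain} it meets at least one. This proves the formula.

Finally, each $v\in\cv(p)$ is the nearest critical value of $p$ for some
$v'\in\cv(q)$. So the maximum equals the Hausdorff distance.
\end{proof}

\noindent\emph{Proof of Theorem A.}
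Clearly, $\rho$ is symmetric. Since the sets of a portrait are disjoint,
$\rho(p,p)=0$. If $\rho(p,q)=0$, then by Lemma~\ref{l:contain} each set of
$\Theta(p)$ lies in a set of $\Theta(q)$, and vice versa. Hence
$\Theta(p)=\Theta(q)$, and $p=q$ by Lemma~\ref{l:bij}.

Suppose that $\rho(p,p')>\rho(p,q)+\rho(q,p')$. Choose intersecting sets
$C\in\Theta(p)$ and $C'\in\Theta(p')$ whose tags $v,v'$ satisfy
$\dist(v,v')=\rho(p,p')$. Since $v\ne v'$, an edge $c$ of $C$ is linked
with an edge $c'$ of $C'$. The points $s$ of the arc $[v,v']\subset T$
with
$$
\dist(v,s)>\rho(p,q)\qquad\text{and}\qquad\dist(s,v')>\rho(q,p')
$$
form a nonempty open subarc. Choose such a point $s$ other than the point
of $[v,v']$ nearest to the root. Then $T_s$ contains exactly one of
$v,v'$. By symmetry we may assume that it contains $v$.

Apply Lemma~\ref{l:cross} to $\Theta(q)$ and the arc $I_s$. If $c$ meets a
set of $\Theta(q)$ with tag outside $T_s$, then
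$\rho(p,q)\ge\dist(v,s)$. If $c'$ meets a set of $\Theta(q)$ with tag in
$T_s$, then $\rho(q,p')\ge\dist(s,v')$. Both contradict the choice of
$s$. So $\rho$ is a metric.

By Lemma~\ref{l:local}, the identity map from $\Pc(T)$ with its usual
topology to $(\Pc(T),\rho)$ is continuous. Since $\Pc(T)$ is compact, it
is a homeomorphism. The last claim is Lemma~\ref{l:local}. \hfill\qed

\begin{cor}\label{c:clopen}
In the notation of Definition~\ref{d:slice}, the slice $\Ss_\Phi$ is open
and closed in $\Pc(T'\cup Z)$. In particular, it is compact.
\end{cor}

\begin{proof}
Points of $Z$ are isolated in $T'\cup Z$. Let $p,q\in\Pc(T'\cup Z)$ with
$\rho(p,q)$ small. Then a set of $\Theta(p)$ with tag $z\in Z$ meets only
sets of $\Theta(q)$ with tag $z$, and vice versa. By
Lemma~\ref{l:contain}, the two portraits have the same sets with tags in
$Z$. So the collection of these sets is locally constant on
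$\Pc(T'\cup Z)$.
\end{proof}

\section{Slices with Fixed Critical Sets}\label{s:slices}

In this section we construct a portrait that avoids given critical sets.
Until the proof of Theorem B we work in the following setting.

\begin{staa}
We are given tagged critical sets $C_1,\dots,C_N$ and closed balls
$B_1,\dots,B_N\subset T$, where $B_j$ is centered at $\tau(C_j)$ and may
have radius zero. If $B_j\cap B_l=\0$, then $C_j\cap C_l=\0$.
\end{staa}

Our aim is a tagged portrait in which only sets with tags in $B_j$ meet
$C_j$. Let $s_j$ be the point of $B_j$ nearest to the root, so that
$B_j\subset T_{s_j}$. The tags of the portrait will lie in the finite set
$S=\{o,s_1,\dots,s_N\}$.

\begin{dfn}[Clusters]
For $s\in T$, set
$$
W_s=\si^{-1}(I_s)\ \cup\bigcup_{B_j\subset T_s}C_j .
$$
An \emph{$s$-cluster} is the convex hull of a component of $W_s$.
\end{dfn}

The only $o$-cluster is $\cdisk$. For $s\ne o$, the set $\si^{-1}(I_s)$
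consists of $d$ disjoint closed arcs, possibly degenerate, which we call
\emph{$s$-arcs}. The sets $C_j$ in the union have their vertices in
$s$-arcs. So every $s$-cluster is the convex hull of some of the
$s$-arcs.

\begin{lem}\label{l:clusters}
The following statements hold.
\begin{enumerate}
\item Distinct $s$-clusters are disjoint.
\item If $s'\in T_s$, then every $s'$-cluster lies in an $s$-cluster.
\item If $T_s\cap T_{s'}=\0$, then $s$-clusters are disjoint from
$s'$-clusters.
\item If $B_j\cap T_s=\0$, then $C_j$ is disjoint from all $s$-clusters.
\end{enumerate}
\end{lem}

\begin{proof}
If two path connected compact subsets of $\cdisk$ are disjoint, then
their intersections with $\uc$ do not interlace, so these intersections
have disjoint convex hulls. This gives (1). In (2) we have
$W_{s'}\subset W_s$. In (3), the arcs $I_s$ and $I_{s'}$ are disjoint, so
$W_s\cap W_{s'}=\0$ by the Standing Assumption. In (4), the angle of $C_j$
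lies outside $I_s$, so $C_j\cap W_s=\0$, again by the Standing Assumption.
In both cases the first remark applies.
\end{proof}

We now define critical sets with tags in $S$, moving from the endpoints
of $T$ toward the root. Let $s\in S$. Suppose that the sets with tags in
$T_s\sm\{s\}$ have been defined and form a critical collection
$\Theta_{>s}$, possibly empty. By \eqref{e:order}, no point of
$\si^{-1}(a_s)$ is a vertex of a set of $\Theta_{>s}$. Call two points of
$\si^{-1}(a_s)$ \emph{equivalent} if they lie in the same $s$-cluster and
in the same region of $\Theta_{>s}$. The sets with tag $s$ are the convex
hulls of the equivalence classes with more than one point.

Clusters and regions are convex. So each set with tag $s$ lies in an
$s$-cluster and in a region of $\Theta_{>s}$. It is therefore disjoint
from the other sets with tag $s$ and from the sets of $\Theta_{>s}$. By
Lemma~\ref{l:clusters}(3), it is also disjoint from the sets with tags
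$s'$ such that $T_s\cap T_{s'}=\0$. Hence the induction continues. It
ends with a tagged critical collection $\Theta$.

\begin{lem}\label{l:full}
The collection $\Theta$ is a critical portrait.
\end{lem}

\begin{proof}
Let $m$ be the total multiplicity of $\Theta_{>o}$. This collection has
$m+1$ regions, and a region $U$ contains $e_U$ points of $\si^{-1}(0)$
(see Subsection~\ref{ss:regions}). Since the only $o$-cluster is
$\cdisk$, these points form one equivalence class. So the total
multiplicity of $\Theta$ is
$$
m+\sum_U(e_U-1)=m+d-(m+1)=d-1.\qedhere
$$
\end{proof}

The next lemma shows that the sets of $\Theta$ hold each cluster
together.

\begin{lem}\label{l:connected}
Let $s\in S\sm\{o\}$, and let $K$ be an $s$-cluster. Let $K^*$ be the
union of the $s$-arcs in $K$ and of those sets of $\Theta$ that have tags
in $T_s$ and lie in $K$. Then $K^*$ is connected.
\end{lem}

\begin{proof}
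Each set of $\Theta$ in $K^*$ has its vertices in $s$-arcs of $K$. So it
is enough to connect two distinct $s$-arcs $A,A'$ of $K$ such that $A'$ is
the next one after $A$ in the positive direction. Let $x$ be the terminal
point of $A$, and let $x'$ be the initial point of $A'$. Then
$\si(x)=b_s$ and $\si(x')=a_s$, and the chord $\overline{xx'}$ is an edge
of $K$.

By Lemma~\ref{l:clusters}(2), each set of $\Theta_{>s}$ lies in an
$s$-cluster. By \eqref{e:order}, it has neither $x$ nor $x'$ as a vertex.
So it misses $\overline{xx'}$. Hence $x$ and $x'$ lie in the same region
$U$ of $\Theta_{>s}$.

Move along $\bd(U)$ from $x$ in the negative direction. The value of
$\si$ decreases from $b_s$. Stop at the first point $y$ where it reaches
$a_s$; if $a_s=b_s$, then $y=x$. The path from $x$ to $y$ consists of
parts of $s$-arcs and of edges of sets of $\Theta_{>s}$. It is thus
covered by the $s$-clusters. Being connected, it lies in $K$, and
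therefore in $K^*$.

The points $y$ and $x'$ of $\si^{-1}(a_s)$ both lie in $K$ and in $U$. So
they coincide or are vertices of one set of $\Theta$ with tag $s$, and
this set lies in $K$. In both cases $A$ and $A'$ are connected in $K^*$.
\end{proof}

\begin{prop}\label{p:avoid}
If a set $C\in\Theta$ meets $C_j$, then $\tau(C)\in B_j$.
\end{prop}

\begin{proof}
Let $s=\tau(C)$, and suppose that $s\notin B_j$. Since $B_j$ is
connected, it is either disjoint from $T_s$ or contained in
$T_s\sm\{s\}$. In the first case, $C$ misses $C_j$ by
Lemma~\ref{l:clusters}(4), because $C$ lies in an $s$-cluster.

In the second case, $s_j\in T_s\sm\{s\}$. Then $s_j\ne o$ and
$s\notin T_{s_j}$. The set $C_j$ lies in an $s_j$-cluster $K$. The set $C$
is disjoint from all $s_j$-arcs by \eqref{e:order}. It is also disjoint
from all sets of $\Theta$ with tags in $T_{s_j}$. So $C$ misses $K^*$. By
Lemma~\ref{l:connected}, $K^*$ lies in one component of $\cdisk\sm C$.
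This component is convex, so it contains the convex hull $K$ of $K^*$.
Hence $C$ misses $C_j$.
\end{proof}

\noindent\emph{Proof of Theorem B.}
The slice $\Ss_\Phi$ is compact by Corollary~\ref{c:clopen}. So it is
enough to consider finitely many points $p_i\in\Ss_\Phi$ and radii $r_i$
with $\rho(p_i,p_l)\le r_i+r_l$. Form a list of critical sets and balls as
follows. Take each set of $\Phi$ with the ball of radius $0$ about its
tag. For each $i$, take each set of $\Theta(p_i)\sm\Phi$ with the ball of
radius $r_i$ about its tag.

Let us check the Standing Assumption. A set of $\Phi$ belongs to every
$\Theta(p_i)$, so it meets no other set of the list. If
$C\in\Theta(p_i)\sm\Phi$ meets $C'\in\Theta(p_l)\sm\Phi$, then
$\dist(\tau(C),\tau(C'))\le r_i+r_l$, so their balls meet.

Let $\Theta$ be the portrait constructed above. By Lemma~\ref{l:bij},
$\Theta=\Theta(q)$ for some $q\in\Pc(T)$. We claim that $q\in\Ss_\Phi$. The
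subtree $T'$ contains the root. So if a ball is centered in $T'$, then its
point nearest to the root lies in $T'$. Hence $S\subset T'\cup Z$. For
$z\in S\cap Z$ we have $T_z=\{z\}$ and $\Theta_{>z}=\0$. The $z$-clusters
are the sets of $\Phi$ with tag $z$ and single points. Therefore the sets
of $\Theta$ with tags in $Z$ are exactly the sets of $\Phi$, and the claim
follows.

By Proposition~\ref{p:avoid}, if a set of $\Theta(q)$ meets a set of
$\Theta(p_i)$, then their tags are at most $r_i$ apart. Thus
$\rho(q,p_i)\le r_i$ for all $i$. \hfill\qed

\section{Spines of Hurwitz Varieties}\label{s:spine}

Fix a Hurwitz variety $\Hc=\Hc(Z,\lambda)$. If $r=0$, then $\Hc$ is finite
by Theorem~\ref{t:ll}, and there is nothing to prove. So we assume that
$r\ge1$. Choose a piecewise linear bouquet $\Gamma\subset\C\sm Z$ of $|Z|$
loops with common point $v_0$. We require that the loops bound disjoint
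open disks, each containing exactly one point of $Z$.

\subsection{Deformation onto the Spine}

The sets $\Hc$ and $\Hc_\Gamma$ are semialgebraic, and $\Hc_\Gamma$ is
compact by Lemma~\ref{l:compact}. By the triangulation theorem for
semialgebraic sets \cite[Chapter 9]{bcr98}, both have the homotopy type of
CW complexes, $\Hc_\Gamma$ is homeomorphic to a finite polyhedron, and
$\Hc_\Gamma$ is a strong deformation retract of a neighborhood $V$ in
$\Hc$. By Theorem~\ref{t:ll}, the free critical values define a
finite-to-one map $\Hc_\Gamma\to\mathrm{Sym}^r(\Gamma)$. So
$\dim\Hc_\Gamma\le r$.

\begin{lem}\label{l:spine}
The inclusion $\Hc_\Gamma\subset\Hc$ is a homotopy equivalence.
\end{lem}

\begin{proof}
Let $X_\varepsilon$ be the closed $\varepsilon$-neighborhood of $\Gamma$ in
$\C$. For small $\varepsilon$, the sets $\Hc_{X_\varepsilon}$ are compact,
and they decrease to $\Hc_\Gamma$ as $\varepsilon\to0$. Fix $\varepsilon$
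such that $\Hc_{X_\varepsilon}\subset V$.

Let $X\subset\C\sm Z$ be compact. Every component of $\C\sm(\Gamma\cup Z)$
is an annulus with one end at $\Gamma$ and the other end at a point of
$Z\cup\{\infty\}$. Pushing toward $\Gamma$ in each annulus, we get a smooth
isotopy $g_t$ of $\C$, $0\le t\le1$, with compact support disjoint from
$\Gamma\cup Z$, such that $g_0=\mathrm{id}$ and
$g_1(X)\subset X_\varepsilon$.

Let $p\in\Hc$. By the measurable Riemann mapping theorem, there is a
unique quasiconformal homeomorphism $k_{t,p}$ of $\C$ that has the same
Beltrami coefficient as $g_t\circ p$ and satisfies
$k_{t,p}(\zeta)=\zeta+O(1/\zeta)$ at infinity. Then
$$
p_t=g_t\circ p\circ k_{t,p}^{-1}
$$
is a monic centered polynomial, $p_0=p$, and $\cv(p_t)=g_t(\cv(p))$. The
ramification over $Z$ is unchanged, so $p_t\in\Hc$. The Beltrami
coefficients are uniformly bounded away from $1$ in modulus, and their
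supports are locally uniformly bounded. They converge almost everywhere
when $(t,p)$ converges. Hence $p_t$ depends continuously on $(t,p)$. If
$p\in\Hc_\Gamma$, then $\cv(p_t)$ is constant in $t$, so $p_t=p$ by
Theorem~\ref{t:ll}.

This homotopy moves $\Hc_X$ into $V$ and fixes $\Hc_\Gamma$ pointwise.
Follow it by the deformation retraction of $V$. We see that every compact
subset of $\Hc$ can be deformed into $\Hc_\Gamma$ by a homotopy that fixes
its points in $\Hc_\Gamma$. So the inclusion is a weak homotopy
equivalence, and hence a homotopy equivalence.
\end{proof}

\subsection{The Metric on the Spine}

Give $\Gamma$ a path metric in which each loop has length $10d$. For
$p,q\in\Hc_\Gamma$, let $\eta(p,q)$ be the Hausdorff distance in $\Gamma$
between the sets of free critical values of $p$ and $q$. This is a
continuous pseudometric. Define the \emph{length} of a path in
$\Hc_\Gamma$ in the usual way, as the supremum over all partitions of the
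sums of $\eta$-distances. Let $\delta(p,q)$ be the infimum of the lengths
of paths from $p$ to $q$. Clearly, $\eta\le\delta$.

\begin{prop}\label{p:chart}
Every $p\in\Hc_\Gamma$ has a compact neighborhood $B$ on which $\delta$ is
an injective metric inducing the usual topology. Moreover, $B$ contains
all $q$ with $\delta(p,q)<1/3$.
\end{prop}

\begin{proof}
The polynomial $p$ has at most $d-1$ free critical values. So each loop of
$\Gamma$ contains an open interval at distance more than $1$ from $v_0$
and from these values. Remove one such interval from each loop. We get a
tree $T'$ that contains the closed $1$-neighborhood of the free critical
values of $p$. Join $v_0$ to each $z\in Z$ by an arc of length $1$ inside
the disk that contains $z$, and call the resulting tree $T$. Choose an
endpoint of $T'$ as the root.

Let $\Phi$ consist of the sets of $\Theta(p)$ with tags in $Z$, and set
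$\Ss=\Ss_\Phi$. The collection $\Phi$ determines the ramification over
$Z$, so $\Ss\subset\Hc_{T'}$. By Corollary~\ref{c:clopen}, $\Ss$ is open
and closed in $\Hc_{T'}$. Also, $\Hc_{T'}$ contains all $q\in\Hc_\Gamma$
with $\eta(p,q)\le1$. It follows that $\Ss$ is a neighborhood of $p$ in
$\Hc_\Gamma$, and that
\begin{itemize}
\item[$(*)$] a path in $\Hc_\Gamma$ that starts in $\Ss$ and stays within
$\eta$-distance $1$ of $p$ lies in $\Ss$.
\end{itemize}

We claim that the length of a path $q_t$ in $\Ss$ equals its
$\rho$-length. Small distances between points of $T'$ are the same in $T$
and in $\Gamma$, and all polynomials of $\Ss$ have the same critical values
in $Z$. So, by Theorem A, every parameter $t$ has a neighborhood $J_t$
such that $\rho(q_t,q_{t'})=\eta(q_t,q_{t'})$ for all $t'\in J_t$. By
compactness, any partition of the parameter interval has a refinement in
which each subinterval lies in $J_t$ for one of its endpoints $t$. For
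such a refinement the two sums agree. Since refining does not decrease
either sum, the claim follows.

By Theorem B, $(\Ss,\rho)$ is injective, hence geodesic. So
$\delta\le\rho$ on $\Ss$. Let $B$ be the closed $\rho$-ball of radius $1/3$
about $p$ in $\Ss$. It is compact and injective, and by Theorem A it is a
neighborhood of $p$.

Let $q,q'\in B$. Then $\rho(q,q')\le2/3$ and $\eta(p,q)\le1/3$. By $(*)$,
any path from $q$ to $q'$ of length at most $2/3$ lies in $\Ss$, so its
length is at least $\rho(q,q')$. Hence $\delta=\rho$ on $B$. In the same
way, a path from $p$ of length less than $1/3$ lies in $\Ss$, and therefore
ends in $B$.
\end{proof}

\noindent\emph{Proof of Theorem C.}
By Lemma~\ref{l:spine}, each component of $\Hc$ is homotopy equivalent to a
component $Y$ of $\Hc_\Gamma$. The space $Y$ is homeomorphic to a finite
polyhedron of dimension at most $r$. By Proposition~\ref{p:chart} and the
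connectedness of $Y$, the function $\delta$ is finite on $Y$ and is a
metric inducing its topology. By construction it is a length metric.

Give the universal cover $\widetilde Y$ the lifted length metric. It is
complete and locally compact, because $Y$ is compact. Each of its points
has a neighborhood isometric to a small closed ball in one of the sets
$B$ of Proposition~\ref{p:chart}. Such a ball is injective and has finite
topological dimension, hence finite combinatorial dimension. By
Theorem~\ref{t:ch}, $\widetilde Y$ is injective. \hfill\qed

\medskip

\noindent\emph{Proof of Theorem D.}
Injective spaces are contractible. So, by Theorem C, each component of
$\Hc$ is homotopy equivalent to an aspherical finite polyhedron $Y$. A
group with a finite-dimensional classifying space is torsion-free.

The group $\pi_1(Y)$ acts properly and cocompactly by isometries on the
injective space $\widetilde Y$. An injective space has a conical geodesic
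bicombing that is invariant under all isometries \cite{lan13}. Hence
$\pi_1(Y)$ is semihyperbolic, and semihyperbolic groups have solvable word
and conjugacy problems \cite{ab95}. \hfill\qed

\end{document}
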